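\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsfonts,mathrsfs,amssymb}
\allowdisplaybreaks[4]
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\Cyl}{{\mathbb S}}
\newcommand{\re}{\mathop{\rm Re}\nolimits}

\begin{document}
\title[Fractal dimensions of Julia sets]
{The fractal dimensions of transcendental Julia sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a transcendental entire function and $J(f)$ its Julia set. By a theorem of Baker, $1\le\dim_HJ(f)\le\dim_PJ(f)\le2$. Bishop (Invent. Math., 2018) constructed a Julia set of packing dimension $1$, and Burkart (Conform. Geom. Dyn., 2021) obtained a dense set of packing dimensions in $(1,2)$. We settle the question of which pairs of dimensions occur: all those allowed by Baker's inequality do. More precisely, for any $1\le\alpha\le\beta\le\gamma\le2$ there is an $f$, of any prescribed order of growth, such that
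$$
\dim_HJ(f)=\alpha,\qquad \dim_PJ(f)=\gamma,
$$
and every nonempty bounded open part of $J(f)$ has lower box dimension $\beta$ and upper box dimension $\gamma$.

This follows from a realization theorem. For every Cantor set $C\subset\R$ there is a Julia set which locally has the Hausdorff dimension and, up to constant factors, the covering numbers of the product of $C$ with a circle. In these examples each Fatou component is bounded by finitely many $C^\infty$ Jordan curves.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a transcendental entire function. The Fatou set of $f$ is the largest open set on which the iterates $f^n$ form a normal family, and its complement $J=J(f)$ is the Julia set. We write $M(r,f)=\max_{|z|=r}|f(z)|$. The order of $f$ is
$$
\limsup_{r\to\infty}\frac{\log\log M(r,f)}{\log r}.
$$
This paper determines the values that the Hausdorff, packing and box dimensions of $J(f)$ can take.

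Baker \cite{Ba75} proved that $J(f)$ contains nondegenerate continua. Hence
\begin{equation}\label{baker}
1\le\dim_HJ(f)\le\dim_PJ(f)\le2 .
\end{equation}
Misiurewicz \cite{Mi} showed that $J(e^z)=\CC$, and McMullen \cite{Mc87} found nowhere dense Julia sets of Hausdorff dimension $2$. Stallard \cite{St} showed that every number in $(1,2)$ is the Hausdorff dimension of some $J(f)$. Her functions have a bounded set of singular values, and for all such functions Rippon and Stallard \cite{RS} proved that
$$
\dim_PJ(f)=2.
$$
Bergweiler \cite{Be12} obtained the same conclusion for another large class of functions.

The first example of packing dimension less than $2$ is due to Bishop \cite{Bi}, who constructed $f$ with
$$
\dim_HJ(f)=\dim_PJ(f)=1 .
$$
Its Fatou components are infinitely connected and are bounded by $C^1$ curves. Burkart and Lazebnik \cite{BL} gave a different example of Hausdorff dimension $1$, with finitely connected Fatou components. Burkart \cite{Bu} modified Bishop's construction and showed that for $s\in(1,2)$ and $\varepsilon>0$ there is an $f$ with
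\begin{equation}\label{burkart}
s-\varepsilon\le\dim_HJ(f)\le\dim_PJ(f)\le s+\varepsilon .
\end{equation}

Thus in the triangle \eqref{baker} these works realize the upper side without its left endpoint, the vertex $(1,1)$, and some unspecified points on or near the diagonal. They leave open the following problem (see the discussions in \cite{Bi,Bu}): {\it which pairs occur as $(\dim_HJ(f),\dim_PJ(f))$? In particular, is every number in $(1,2)$ a packing dimension, and can one have $\dim_HJ(f)<\dim_PJ(f)<2$?}

We solve this problem, and we prescribe the lower box dimension and the order at the same time. For a bounded set $A$, let $N(A,\delta)$ be the least number of sets of diameter at most $\delta$ needed to cover $A$. A Cantor set is a nonempty compact, perfect, nowhere dense subset of $\R$. Our results are as follows.

\begin{theo}\label{main}
Let $1\le\alpha\le\beta\le\gamma\le2$ and $0\le\varrho\le\infty$. There is a transcendental entire function $f$ of order $\varrho$ such that
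$$
\dim_HJ(f)=\alpha\ \ \ \text{ and }\ \ \ \dim_PJ(f)=\gamma,
$$
and for every bounded open set $U$ that meets $J(f)$,
$$
\underline{\dim}_B(J(f)\cap U)=\beta\ \ \ \text{ and }\ \ \ \overline{\dim}_B(J(f)\cap U)=\gamma .
$$
\end{theo}

\begin{theo}\label{realize}
Let $C\subset\R$ be a Cantor set and $0\le\varrho\le\infty$. There is a transcendental entire function $f$ of order $\varrho$ such that for every bounded open set $U$ that meets $J(f)$,
\begin{equation}\label{form-H}
\dim_H(J(f)\cap U)=1+\dim_HC,
\end{equation}
and, with a constant $c=c(f,U)\ge1$,
\begin{equation}\label{form-N}
c^{-1}\,\frac{N(C,\delta)}{\delta}\le N(J(f)\cap U,\delta)\le c\,\frac{N(C,\delta)}{\delta},\qquad 0<\delta\le1 .
\end{equation}
Moreover
\begin{equation}\label{form-P}
\dim_PJ(f)=1+\overline{\dim}_B\,C .
\end{equation}
\end{theo}

\begin{theo}\label{smooth}
In Theorems \ref{main} and \ref{realize}, $f$ can be chosen so that every Fatou component is a bounded wandering domain whose boundary consists of finitely many disjoint $C^\infty$ Jordan curves. If $\varrho=0$ and $\omega$ is any function with $\omega(r)/r^n\to\infty$ as $r\to\infty$ for all $n$, one can also have $M(r,f)\le\omega(r)$ for all large $r$.
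\end{theo}

\begin{rem}
{\rm
1) By \eqref{baker}, Theorem \ref{main} lists all possible pairs. It also lists all possible triples, since for any transcendental entire $f$ the upper box dimension of $J(f)\cap U$ equals $\dim_PJ(f)$ when $\overline U$ avoids the exceptional point of $f$, if there is one (\cite{RS}).

2) The case $\alpha=\gamma$ removes the $\varepsilon$ from \eqref{burkart}. We know of no earlier transcendental entire function with $\alpha<\gamma<2$, with $(\alpha,\gamma)=(1,2)$, or with $\beta<\gamma$. In the last case the box dimension of the Julia set does not exist.

3) Theorem \ref{smooth} raises the regularity $C^1$ of \cite{Bi,BL} to $C^\infty$. Arbitrarily slow growth is already a feature of Bishop's example.
}
\end{rem}

Let us explain where the method comes from. A Cookie-Cutter set is the repeller of a single expanding map, and its Hausdorff and box dimensions agree. Ma, Rao and Wen \cite{MRW} studied Cookie-Cutter-like sets, for which the $n$-th iterate is replaced by a composition $f_n\circ\cdots\circ f_1$ of different maps obeying uniform bounds. In their work on the spectrum of the Sturm Hamiltonian, Liu, Qu and Wen \cite{LQW} observed that uniform bounds are not needed. The principle of bounded variation survives unbounded expansion, provided that the oscillation of $f_n'$ is controlled {\it relative to} $\inf|f_n'|$. The Hausdorff and upper box dimensions of the spectrum are then the lower and upper limits of a sequence of pre-dimensions, and these limits can differ.

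We use this idea, though none of the theorems of \cite{LQW}. An escaping orbit of a transcendental function never returns to a region it has visited, so it sees a sequence of different maps. We take
$$
f(z)=e^Lz\prod_{j\ge0}\bigl(1-(z/r_j)^{n_j}\bigr).
$$
Products with zeros on widely separated circles go back to Baker \cite{Ba76,Ba85} and are the basis of \cite{Bi,Bu}. Between two circles of zeros, and in the coordinate $\log z$, the map $f$ is close to an affine map. The slopes are unbounded, but the relative errors are summable along orbits. This gives bounded variation, and from it we obtain one smooth change of coordinates that makes $f$ exactly affine away from the circles of zeros.

The main new point is the position of the circles. We place a copy of $C$ in a fundamental interval of the radial dynamics, and we put {\it exactly one} circle of zeros on the forward orbit of each gap of $C$. The preimages of the zeros then accumulate on a copy of $C\times\T$, where $\T$ is a circle, so this copy lies in the Julia set. After meeting its circle of zeros, each gap becomes a doubly connected wandering domain. (The first such domains were found by Kisaka and Shishikura \cite{KS}. Cantor sets of circles appear for rational maps in \cite{Mc88}.) In \cite{Bu} the dimension comes from a polynomial-like part of $f$. Here it comes from escaping points, and so $C$ need not be self-similar.

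It remains to control the rest of the Julia set, which consists of small copies of parts of $J$ around the preimages of $0$. We show that a fundamental piece of $J$ satisfies an equation like that of an inhomogeneous self-similar set, with contraction ratios of sum at most $1/2$. In general such copies can raise the lower box dimension (see Fraser \cite{Fr}). The factor $\T$ prevents this, and we get the sharp estimate \eqref{form-N}.

\medskip

The paper is organized as follows. Section \ref{model} defines $f$ and its affine model. Section \ref{prepare} states three properties of $f$. Assuming these, we prove the dimension formulas in Section \ref{dimension} and finish the proofs of the main theorems in Section \ref{finish}. The three properties are proved in Sections \ref{bdvar}, \ref{straight} and \ref{julia}.

\section{The function and its affine model}\label{model}

Throughout, $L$ is a large absolute constant. It is subject to finitely many lower bounds, none of which depends on $C$ or on the choices made below. One of them is that
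\begin{equation}\label{sum}
\sum_m(L+|\xi_m|)^4\exp\bigl(-\tfrac1{10}\sqrt{L+|\xi_m|}\bigr)\le10^{-3}
\end{equation}
for every real sequence $(\xi_m)$ with $\xi_{m+1}\ge\xi_m+1$.

Fix a Cantor set $C$. An affine change of $C$ alters $N(C,\delta)$ by a bounded factor, so we may assume $\min C=-3L/4$ and $\max C=-L/4$. Let $G_1,G_2,\cdots$ be the bounded components of $\R\setminus C$, and put $G_0=(-L/4,L/4)$. Let $c_j$ be the midpoint of $G_j$. We have the disjoint union
$$
\Delta:=[-3L/4,L/4)=C\cup\bigcup_{j\ge0}G_j .
$$

We shall choose numbers $0=x_0<x_1<\cdots$ tending to infinity, and integers $n_j,d_j$ with
$$
d_0=n_0=1,\qquad d_{j+1}=d_j+n_j,\qquad n_j\ge d_j .
$$
Thus $n_j\ge d_j\ge2^j$. Write $X_j=\max\{1,x_j\}$ and $x_{-1}=-\infty$. Define
\begin{equation}\label{def-f}
f(z)=e^Lz\prod_{j\ge0}\bigl(1-(ze^{-x_j})^{n_j}\bigr),\qquad
\varphi(x)=L+x+\sum_{j\ge0}n_j\max\{x-x_j,0\}.
\end{equation}
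Then $f$ is a transcendental entire function with a repelling fixed point at $0$. The map $\varphi$ is an increasing homeomorphism of $\R$. It has slope $d_j$ on $(x_{j-1},x_j)$ and satisfies $\varphi(x)\ge x+L$. Since $\varphi(-3L/4)=L/4$, the intervals
$$
\Delta_k=\varphi^k(\Delta),\qquad k\in\Z,
$$
form a partition of $\R$, ordered from left to right. For $k\le0$ we have $\Delta_k=\Delta+kL$.

\begin{lem}\label{choice}
The numbers $x_j,n_j$ and integers $0=k_0<k_1<\cdots$ can be chosen so that, for suitable $g_j>0$,
$$
H_j:=\varphi^{k_j}(G_j)=(x_j-g_j,\,x_j+g_j)
$$
and
\begin{equation}\label{cond}
g_j\ge\sqrt{L+x_j}\quad(j\ge0),\qquad x_j\ge d_jX_{j-1}^2\quad(j\ge1).
\end{equation}
The choice is inductive. At step $j\ge1$ one may require $x_j$ to exceed any given number, and afterwards $n_j$ may be any integer $\ge d_j$.
\end{lem}

\begin{proof}
For $j=0$ we have $g_0=L/4\ge\sqrt L$. Let $j\ge1$ and suppose that the data with index less than $j$ are chosen. Let $\tilde\varphi$ be defined like $\varphi$, with the sum restricted to these indices. On $[x_{j-1},\infty)$ it is affine with slope $d_j\ge2$, and $\tilde\varphi(x)\ge x+L$. So both the length and the midpoint of $\tilde\varphi^k(G_j)$ are asymptotic to positive multiples of $d_j^k$ as $k\to\infty$. Take $k_j>k_{j-1}$ large, and let $x_j$ and $g_j$ be the midpoint and the half length of $\tilde\varphi^{k_j}(G_j)$. Then \eqref{cond} holds.

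Whatever the later choices are, $\varphi=\tilde\varphi$ on $(-\infty,x_j]$. This half line contains $\tilde\varphi^k(G_j)$ for $k<k_j$. Hence $\varphi^{k_j}(G_j)=\tilde\varphi^{k_j}(G_j)$.
\end{proof}

From now on $f$ is any function obtained in this way. Note that \eqref{cond} gives $x_j\ge x_{j-1}+1$ and $x_j\ge d_j$ for $j\ge1$. Put
$$
K=\bigcup_{k\in\Z}\varphi^k(C).
$$
The following facts are immediate from the construction.
\begin{itemize}
\item[(A)] $K$ is closed. The components of $\R\setminus K$ are the intervals $\varphi^m(H_j)$, $j\ge0$, $m\in\Z$, and these are pairwise distinct.
\item[(B)] The break point $x_j$ lies in $H_j\subset\Delta_{k_j}$. In particular each $\Delta_k$ contains at most one break point.
\item[(C)] $\varphi^{k_j}:G_j\to H_j$ is affine with an integer slope $\Lambda_j$, and it sends $c_j$ to $x_j$.
\end{itemize}

Let $\T=\R/2\pi\Z$ and let $\Cyl=\CC/2\pi i\Z=\R\times\T$ be the cylinder with its flat metric. Open discs in $\CC$ or $\Cyl$ are denoted by $\DD(w,r)$. Where $f(e^w)\neq0$, define $F(w)\in\Cyl$ by $e^{F(w)}=f(e^w)$. Write $u_l=e^{n_l(w-x_l)}$. The {\it affine model} $\Phi:\Cyl\to\Cyl$ and its slope $d$ are
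$$
\Phi(w)=L+w+\sum_{l<j}\bigl(n_l(w-x_l)+\pi i\bigr),\qquad d(w)=d_j\qquad(x_{j-1}<\re w\le x_j).
$$
The map $\Phi$ sends $\{x\}\times\T$ onto $\{\varphi(x)\}\times\T$. Since $1-u_l=-u_l(1-u_l^{-1})$, for $x_{j-1}<\re w<x_j$ we have
\begin{equation}\label{def-E}
F=\Phi+E,\qquad E(w)=\sum_{l<j}\log(1-u_l^{-1})+\sum_{l\ge j}\log(1-u_l).
\end{equation}

\begin{defi}
A point $w\in\Cyl$ is {\em regular} if $|\re w-x_j|\ge g_j/4$ for all $j\ge0$. A {\em chain} is a sequence $w_0,\cdots,w_n$ in $\Cyl$ such that, for $0\le m<n$, the point $w_m$ is regular and $\re w_{m+1}\ge\varphi(\re w_m)-1$. For a chain we write $D_0=1$ and
$$
D_{m+1}=d(w_0)d(w_1)\cdots d(w_m).
$$
\end{defi}

The real parts of a chain increase by at least $L-1$ at each step, so \eqref{sum} applies to them.

\section{Variation, straightening and structure of the Julia set}\label{prepare}

This section states the three properties of $f$ on which the main theorems rest. Their proofs are given in Sections \ref{bdvar}, \ref{straight} and \ref{julia}.

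\subsection{Bounded variation}

\begin{theo}[Bounded variation]\label{bvar}
Let $w_0,\cdots,w_n$ be an orbit of $F$ such that $w_0,\cdots,w_{n-1}$ are regular. Then it is a chain, $F^n$ is holomorphic on $V=\DD(w_0,1/(2D_n))$, and
$$
\tfrac12D_n\le|(F^n)'(w)|\le2D_n,\qquad\forall w\in V .
$$
In particular $F^n(V)\subset\DD(w_n,1)$.
\end{theo}

\subsection{Straightening}

Let $R_j=\{w\in\Cyl:|\re w-x_j|\le g_j/2\}$.

\begin{theo}[Straightening]\label{str}
There is a $C^\infty$ diffeomorphism $B$ of $\Cyl$ such that $|B(w)-w|\le1/2$ for all $w$, the inverse $B^{-1}$ is $2$-Lipschitz, and $B(w)=w$ whenever $|\re w-x_j|\le1$ for some $j$. Moreover the diffeomorphism $h=\exp\circ B^{-1}:\Cyl\to\CC\setminus\{0\}$ satisfies
\begin{equation}\label{conj}
f(h(w))=h(\Phi(w)),\qquad\forall w\notin\bigcup_{j\ge0}R_j .
\end{equation}
\end{theo}

It follows that for every $x\in\R$,
\begin{equation}\label{lip-h}
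|h|\le2e^x\ \text{ and $h$ is $4e^x$-Lipschitz on }\ (-\infty,x]\times\T .
\end{equation}

\subsection{Structure of the Julia set}

Define
$$
A_{j,m}=h(\varphi^m(H_j)\times\T)\quad(j\ge0,\ m\ge1),\qquad J_0=h^{-1}(J)\cap(\Delta\times\T).
$$
If a map $S$ is defined only on a subset of a set $Y$, then $S(Y)$ denotes its image.

\begin{theo}[Structure]\label{struc}
{\rm(i)} We have $h(K\times\T)\subset J$, and $f$ has no critical point in $J$. Each $A_{j,m}$ is a Fatou component, $f(A_{j,m})=A_{j,m+1}$, and every Fatou component is mapped into some $A_{j,m}$ by an iterate of $f$.

{\rm(ii)} There are a countable set $P\subset\{c_j:j\ge0\}\times\T$, a countable family $\mathscr S$ of maps from subsets of $J_0$ into $J_0$, and numbers $r_S>0$ such that
\begin{equation}\label{ifs}
J_0=(C\times\T)\cup P\cup\bigcup_{S\in\mathscr S}S(J_0),\qquad\sum_{S\in\mathscr S}r_S\le\frac12 .
\end{equation}
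Each $S$ is $r_S$-Lipschitz, and $S(J_0)$ lies within distance $r_S$ of a point of $P$.

{\rm(iii)} Each bounded subset of $J$ is covered by $\{0\}$, the sets $h(J_0+kL)$ with $k<0$, and finitely many Lipschitz images of subsets of $J_0$.
\end{theo}

\subsection{Other useful facts}

We write $a\lesssim b$ if $a/b$ is bounded above independently of $\delta\in(0,1]$, and $a\sim b$ if $a\lesssim b\lesssim a$. For a bounded subset $A$ of $\R$, $\CC$ or $\Cyl$, the number $N(A,\delta)$ changes by a bounded factor if $\delta$ is multiplied by a constant, or if $A$ is replaced by its closed $\delta$-neighborhood. Put
$$
\Gamma(\delta)=N(C,\delta)/\delta .
$$
Then $N(C\times\T,\delta)\sim\Gamma(\delta)$. Since $N(C,\cdot)$ is nonincreasing,
\begin{equation}\label{gamma}
\Gamma(\delta/r)\le r\,\Gamma(\delta),\qquad0<r\le1 .
\end{equation}

We use two results from \cite[Chapters 3 and 7]{Fa}. First, $\dim_H(C\times\T)=1+\dim_HC$. Second, if all nonempty relatively open subsets of a compact set have the same upper box dimension, then this number is the packing dimension of the set.

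We also use that $J$ is completely invariant, and that the backward orbit of a point of $J$ is dense in $J$ whenever it is infinite (\cite{Be93}). For our $f$ this applies to the point $0$.

\begin{lem}\label{null}
Let $Y\subset\Cyl$ be bounded and $Y=Y'\cup\bigcup_SS(Y)$, where $S$ runs over countably many maps from subsets of $Y$ into $Y$. Suppose that $S$ is $r_S$-Lipschitz and $\sum_S r_S\le1/2$. Then there is a set $W\subset Y$ of zero one-dimensional Hausdorff measure such that every point of $Y\setminus W$ equals $S_1\circ\cdots\circ S_n(w)$ for some $n\ge0$, some $S_1,\cdots,S_n$ and some $w\in Y'$.
\end{lem}

\begin{proof}
Let $W_n$ be the union of all sets $S_1\circ\cdots\circ S_n(Y)$, with $W_0=Y$. The diameters of these sets have sum at most $2^{-n}\operatorname{diam}Y$. So $W=\bigcap_nW_n$ has zero measure. A point of $W_n\setminus W_{n+1}$ has the required form.
\end{proof}

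\section{Dimension formulas}\label{dimension}

In this section we prove \eqref{form-H}, \eqref{form-N} and \eqref{form-P} for every $f$ given by Lemma \ref{choice}. Fix a bounded open set $U$ that meets $J$.

\subsection{Lower bounds}

Choose $z\in U$ and $n\ge0$ with $f^n(z)=0$. Since $J$ contains no critical point, $f^n$ maps a neighborhood of $z$ in $U$ conformally onto a neighborhood of $0$. For large negative $k$, the latter contains $h((C+kL)\times\T)$, which is a subset of $J$ by Theorem \ref{struc} (i). So $J\cap U$ contains a bi-Lipschitz image of $C\times\T$. Hence
$$
\dim_H(J\cap U)\ge1+\dim_HC,\qquad N(J\cap U,\delta)\gtrsim\Gamma(\delta).
$$

\subsection{$\dim_H(J\cap U)\le1+\dim_HC$}

By \eqref{ifs} and Lemma \ref{null}, $J_0$ is the union of a set of dimension at most $1$ and countably many Lipschitz images of subsets of $(C\times\T)\cup P$. So $\dim_HJ_0\le1+\dim_HC$. Theorem \ref{struc} (iii) gives the same bound for $J\cap U$. This proves \eqref{form-H}.

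\subsection{$N(J\cap U,\delta)\lesssim\Gamma(\delta)$}

The left endpoints of the gaps $G_j$ with $j\ge1$ and $|G_j|>\delta$ belong to $C$ and are more than $\delta$ apart. So there are at most $N(C,\delta)$ such gaps. For every other $j\ge1$, the point $c_j$ is within $\delta$ of $C$. Hence there is a constant $a$ such that, for $0<\delta\le1$, the closed $\delta$-neighborhood of $(C\cup\{c_j:j\ge0\})\times\T$ can be covered by $a\Gamma(\delta)$ sets of diameter at most $\delta$.

This neighborhood contains $C\times\T$, $P$, and all $S(J_0)$ with $r_S\le\delta$. By \eqref{ifs},
\begin{equation}\label{recur}
N(J_0,\delta)\le a\Gamma(\delta)+\sum_{S:\ r_S>\delta}N(J_0,\delta/r_S).
\end{equation}

\noindent{\bf Claim:} $N(J_0,\delta)\le2a\Gamma(\delta)$ for $0<\delta\le1$.

\smallskip

\noindent$\lhd$ If $\delta\ge1/2$, the sum in \eqref{recur} is empty. Suppose that the claim holds on $[2^{-l},1]$, and let $\delta\ge2^{-l-1}$. Each number $\delta/r_S$ in \eqref{recur} belongs to $[2^{-l},1)$. So by \eqref{gamma},
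$$
N(J_0,\delta)\le a\Gamma(\delta)+2a\sum_Sr_S\,\Gamma(\delta)\le2a\Gamma(\delta).
$$
The claim follows by induction on $l$. \hfill$\rhd$

\smallskip

Now apply Theorem \ref{struc} (iii). The finitely many Lipschitz images need $\lesssim\Gamma(\delta)$ sets. For $k<0$ put $t_k=4e^{L/4+kL}<1$. By \eqref{lip-h}, $h(J_0+kL)$ is a $t_k$-Lipschitz image of $J_0$ and lies in $\DD(0,t_k)$. The pieces with $t_k\le\delta$ are therefore covered, together with $0$, by a bounded number of sets. By the claim and \eqref{gamma}, the other pieces need at most $2a\Gamma(\delta)\sum_{k<0}t_k$ sets. This proves \eqref{form-N}.

\subsection{$\dim_PJ=1+\overline{\dim}_B\,C$}

By \eqref{form-N}, every nonempty relatively open subset of the compact set $\overline{J\cap\DD(0,n)}$ has upper box dimension $1+\overline{\dim}_B\,C$. So this number is its packing dimension. Taking the union over $n$ gives \eqref{form-P}.

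\section{Proof of Theorems \ref{main}, \ref{realize} and \ref{smooth}}\label{finish}

\noindent{\bf Proof of Theorem \ref{realize}.}
It remains to arrange the order. By Jensen's formula, $\varphi(x)$ is the mean of $\log|f|$ on the circle $|z|=e^x$. On this circle
$$
|1-u_l|\le\max\{1,|u_l|\}\,(1+e^{-|x-x_l|}),
$$
and $\sum_le^{-|x-x_l|}\le4$. Hence
\begin{equation}\label{maxmod}
\varphi(x)\le\log M(e^x,f)\le\varphi(x)+4 .
\end{equation}
Since $d_{j+1}\le2n_j$, we also have
\begin{equation}\label{phi-bd}
\varphi(x_j+1)\ge n_j,\qquad\varphi(x)\le L+2n_jx\quad(x_j\le x\le x_{j+1}).
\end{equation}
So the order of $f$ is $\limsup_j(\log n_j)/x_j$. For $j\ge1$ take $n_j=\max\{d_j,\lceil e^{\varrho x_j}\rceil\}$ if $\varrho<\infty$, and $n_j=\lceil e^{x_j^2}\rceil$ if $\varrho=\infty$. Since $d_j\le x_j$, these choices are allowed and the order is $\varrho$. \hfill$\Box$

\medskip

For Theorem \ref{main} we need Cantor sets with three given dimensions. We use symmetric Cantor sets, whose dimensions are given by their pre-dimensions. This is well known (see \cite{FWW} for more general results). We include the argument in order to cover the boundary cases.

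\begin{prop}\label{cantor}
For $0\le\sigma\le\mu\le\tau\le1$ there is a Cantor set $C$ with
$$
\dim_HC=\sigma,\qquad\underline{\dim}_B\,C=\mu,\qquad\overline{\dim}_B\,C=\tau .
$$
\end{prop}

\begin{proof}
Given $t_k\in(0,1)$, put $\ell_0=1$ and $\ell_k=2^{-1/t_k}\ell_{k-1}$. Start from $[0,1]$, and at step $k$ replace each interval by its two extreme subintervals of length $\ell_k$. Call the limit set $C_1$. Its pre-dimensions $s_k$ are defined by $2^k\ell_k^{s_k}=1$, so $1/s_k$ is the mean of $1/t_1,\cdots,1/t_k$.

A set of diameter $\delta\in[\ell_{k+1},\ell_k)$ meets at most two intervals of step $k$. So $2^{k-1}\le N(C_1,\delta)\le2^{k+1}$, and the uniform measure on $C_1$ gives such a set mass at most $2^{1-k}\le4\delta^{s_{k+1}}$. With the mass distribution principle we get
$$
\dim_HC_1=\underline{\dim}_B\,C_1=\liminf_{k\to\infty}s_k,\qquad\overline{\dim}_B\,C_1=\limsup_{k\to\infty}s_k .
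$$
Take $\sigma_l,\tau_l\in(0,1)$ tending to $\sigma,\tau$. Let $t_k$ equal $\sigma_1,\tau_1,\sigma_2,\tau_2,\cdots$ on consecutive blocks of indices. Make the $l$-th block so long that at its end $s_k$ is within $1/l$ of the value used on it. Since $s_k$ is monotone on each block, $\liminf s_k=\sigma$ and $\limsup s_k=\tau$.

The same construction gives a Cantor set $C_0\subset[0,1]$ of box dimension $0$ with $0\in C_0$. Let $a_n=2^{-n}$ if $\mu=0$, $a_n=n^{1-1/\mu}$ if $0<\mu<1$, and $a_n=1/\log(n+1)$ if $\mu=1$. The set $A=\{a_n:n\ge1\}$ has box dimension $\mu$. Put
$$
C_2=\{0\}\cup\bigcup_{n\ge1}(a_n+2^{-n}C_0).
$$
This is a Cantor set of Hausdorff dimension $0$. Treating the terms with $2^{-n}\le\delta$ together, we get
$$
N(A,\delta)\le N(C_2,\delta)\lesssim N(A,\delta)+\log(1/\delta)\,N(C_0,\delta).
$$
So $C_2$ has box dimension $\mu$. The Cantor set $C=C_1\cup C_2$ satisfies $N(C,\delta)\sim\max\{N(C_1,\delta),N(C_2,\delta)\}$ and has the required dimensions.
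\end{proof}

\noindent{\bf Proof of Theorem \ref{main}.}
Apply Theorem \ref{realize} to the set given by Proposition \ref{cantor} for $(\sigma,\mu,\tau)=(\alpha-1,\beta-1,\gamma-1)$. \hfill$\Box$

\medskip

\noindent{\bf Proof of Theorem \ref{smooth}.}
Let $V$ be a Fatou component. The curves $h(\{x\}\times\T)$, $x\in K$, lie in $J$ and surround arbitrarily large discs, so $V$ is bounded. By Theorem \ref{struc} (i), $V$ is a component of some $f^{-n}(A_{j,m})$, and it is wandering. The boundary of $A_{j,m}$ consists of two disjoint $C^\infty$ Jordan curves.

Let $z\in\partial V$. Then $z\in J$, so $(f^n)'(z)\ne0$ and $f^n(z)\in\partial A_{j,m}$. In a suitable neighborhood of $z$, the set $f^{-n}(A_{j,m})$ is therefore one side of a $C^\infty$ arc. This side is connected and meets $V$, so it lies in $V$. Thus $\partial V$ is a compact one-dimensional $C^\infty$ submanifold of $\CC$, which proves the first assertion.

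If $\varrho=0$, our choice is $n_j=d_j=2^j$. By \eqref{maxmod} and \eqref{phi-bd}, $M(r,f)\le e^{L+4}r^{2^{j+1}}$ for $x_j\le\log r\le x_{j+1}$. It suffices to choose $x_j$, $j\ge1$, so large that $\omega(r)\ge e^{L+4}r^{2^{j+1}}$ whenever $\log r\ge x_j$. \hfill$\Box$

\section{Bounded variation}\label{bdvar}

We first estimate the error $E$ in \eqref{def-E}. Put
$$
\eta(w)=\exp\bigl(-\tfrac1{10}\sqrt{L+|\re w|}\bigr).
$$

\begin{lem}\label{error}
If $w$ is regular, then $d$ is constant on $\DD(w,2)$, and $E$ is holomorphic with $|E|\le\eta(w)$ on this disc. Consequently $|E^{(r)}|\le r!\,\eta(w)$ on $\DD(w,1)$ for all $r\ge0$.
\end{lem}

\begin{proof}
Let $x=\re w$, let $x_j$ be a break point nearest to $x$, and put $\rho=|x-x_j|$. By \eqref{cond}, $\rho\ge\frac14\sqrt{L+x_j}\ge3$. So
$$
L+|x|\le L+x_j+\rho\le16\rho^2+\rho\le25\rho^2 .
$$
The disc $\DD(w,2)$ meets none of the circles $\{x_l\}\times\T$. We have $|\log(1-u)|\le2|u|$ for $|u|\le1/2$, and $n_l\ge2^l$. So on this disc
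$$
|E|\le2\sum_{l\ge0}e^{-2^l(\rho-2)}\le4e^{2-\rho}\le4e^2\eta(w)^2\le\eta(w).
$$
The last assertion is Cauchy's estimate.
\end{proof}

The next lemma shows that the total expansion along a chain is at most polynomial in the real part, however large the $n_j$ are.

\begin{lem}\label{expansion}
Let $w_0,\cdots,w_n$ be a chain with $n\ge1$.

{\rm(i)} If $\re w_{n-1}<x_j$, then $D_n\le X_j^2$.

{\rm(ii)} $D_n\le\max\{1,\re w_n\}^3$.
\end{lem}

\begin{proof}
Write $\xi_l=\re w_l$. Since $X_j$ is nondecreasing, we may assume $x_{j-1}<\xi_{n-1}<x_j$. We use induction on $j$. If $j=0$, then $D_n=1$.

Let $j\ge1$, and let $m$ be the first index with $\xi_m>x_{j-1}$. Then $D_m\le X_{j-1}^2$, by induction if $m\ge1$ and trivially if $m=0$. For $m\le l<n$,
$$
\xi_{l+1}-x_{j-1}\ge\varphi(x_{j-1})-1-x_{j-1}+d_j(\xi_l-x_{j-1})\ge d_j(\xi_l-x_{j-1}).
$$
As $w_m$ is regular, $\xi_m-x_{j-1}\ge1$. So $d_j^{\,l-m}\le\xi_l$ for $m\le l\le n$. Now $D_n=D_md_j^{\,n-m}$. Taking $l=n-1$ and using \eqref{cond}, we get
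$$
D_n\le X_{j-1}^2\,d_j\,x_j\le x_j^2 .
$$
Taking $l=n$, we get $D_n\le X_{j-1}^2\,\xi_n\le\xi_n^3$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{bvar}.}
By Lemma \ref{error}, $|F-\Phi|\le1$ at regular points, so the orbit is a chain. We use induction on $n$, the case $n=0$ being trivial. For $m<n$ we have $D_m\le D_n$, so $F^m(V)\subset\DD(w_m,1)$ by induction. On that disc $F$ is holomorphic, $F'=d(w_m)+E'$, and $|E'|\le\eta(w_m)$. Hence $F^n$ is holomorphic on $V$ and
$$
\frac{(F^n)'(w)}{D_n}=\prod_{m=0}^{n-1}\Bigl(1+\frac{E'(F^m(w))}{d(w_m)}\Bigr).
$$
By \eqref{sum}, $\sum_m\eta(w_m)\le10^{-3}$. So the modulus of the product lies in $[1/2,2]$. \hfill$\Box$

\section{Straightening}\label{straight}

The map $B$ is given by the classical series for the B\"ottcher coordinate, with a cutoff near the circles of zeros.

\medskip

\noindent{\bf Proof of Theorem \ref{str}.}
Choose a $C^\infty$ function $\chi:\R\to[0,1]$ such that
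$$
\chi(x)=
\begin{cases}
0&\text{if }|x-x_j|\le g_j/4\text{ for some }j,\\
1&\text{if }|x-x_j|\ge g_j/4+1\text{ for all }j.
\end{cases}
$$
The intervals $H_j$ are disjoint, so we may assume that $|\chi'|\le2$ and that every derivative of $\chi$ is bounded. We regard $\chi$ as a function of $\re w$ on $\Cyl$. Its support consists of regular points. Define
$$
\Theta_0=\frac{\chi}{d}\,E,\qquad\Theta_{n+1}=\frac{\chi}{d}\cdot(\Theta_n\circ F),
$$
with value $0$ off the support of $\chi$. By Lemma \ref{error} these are $C^\infty$ functions $\Cyl\to\CC$.

Fix $w$ and write $w_m=F^m(w)$ as long as this is defined. The function $\Theta_n$ vanishes near $w$ unless $w_0,\cdots,w_n$ are all regular. In that case, near $w$,
\begin{equation}\label{theta}
\Theta_n=\frac{E\circ F^n}{D_{n+1}}\prod_{m=0}^n\chi\circ F^m .
\end{equation}
In the two claims below we consider only such $n$.

\smallskip

\noindent{\bf Claim 1:} $\sum_n\bigl(|\Theta_n(w)|+\|\nabla\Theta_n(w)\|\bigr)\le1/2$, where $\|\nabla\Theta_n\|$ is the operator norm of the real differential.

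\smallskip

\noindent$\lhd$ We have $|\Theta_n(w)|\le\eta(w_n)$. By Theorem \ref{bvar}, $|(F^m)'(w)|\le2D_{n+1}$ for $m\le n$. So differentiating $E\circ F^n$ in \eqref{theta} contributes at most $2\eta(w_n)$. Differentiating $\chi\circ F^m$ contributes at most $4\eta(w_n)$, and contributes nothing if $\re w_m<-L$. The number of $m\le n$ with $\re w_m\ge-L$ is at most $L+|\re w_n|$. Hence
$$
|\Theta_n(w)|+\|\nabla\Theta_n(w)\|\le7(L+|\re w_n|)\,\eta(w_n),
$$
and the claim follows from \eqref{sum}. \hfill$\rhd$

\smallskip

\noindent{\bf Claim 2:} The series $\Theta=\sum_n\Theta_n$ converges in $C^r$ on compact sets, for every $r$.

\smallskip

\noindent$\lhd$ By Theorem \ref{bvar} and Cauchy's estimate, $|(F^m)^{(l)}(w)|\le l!\,(2D_n)^l$ for $m\le n$ and $l\ge1$. Apply the chain rule and Leibniz' rule to the $n+2$ factors in \eqref{theta}, and use Lemma \ref{error}. Each partial derivative of order $r$ of $\Theta_n$ at $w$ is then bounded by a constant depending only on $r$, times
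$$
(n+2)^rD_n^r\,\eta(w_n)\le(n+2)^r\max\{1,\re w_n\}^{3r}\,\eta(w_n).
$$
Here we used Lemma \ref{expansion} (ii). Since $\re w_n\ge\re w+n$, the right side is $O(n^{-2})$, uniformly for $w$ in a compact set. \hfill$\rhd$

\smallskip

So $\Theta$ is $C^\infty$, bounded by $1/2$, and $\frac12$-Lipschitz. Hence $B(w)=w+\Theta(w)$ is a $C^\infty$ diffeomorphism of $\Cyl$ with $2$-Lipschitz inverse. It is the identity where $\chi=0$.

Where $\chi=1$, the definition of the $\Theta_n$ gives $d\cdot\Theta=E+\Theta\circ F$. At such a point $w'$,
$$
B(F(w'))=\Phi(w')+E(w')+\Theta(F(w'))=\Phi(w')+d(w')\Theta(w')=\Phi(B(w')).
$$
Finally let $w\notin\bigcup_jR_j$ and $w'=B^{-1}(w)$. Then $|\re w'-x_j|\ge g_j/2-1/2\ge g_j/4+1$ for all $j$, so $\chi(w')=1$. This gives \eqref{conj}. \hfill$\Box$

\section{Structure of the Julia set}\label{julia}

We first describe $f$ on the rings $R_j$, where \eqref{conj} is not available. Put
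$$
y_j=\varphi(x_j),\qquad b_j=\varphi(x_j-g_j)=y_j-d_jg_j .
$$
Then $\varphi(H_j)=(b_j,\,y_j+d_{j+1}g_j)$, $b_j\in\Delta_{k_j+1}$ and $b_j\ge b_0=3L/4$. Let
$$
Q_j=\{0\}\cup h((-\infty,b_j]\times\T)
$$
be the closed topological disc enclosed by the annulus $A_{j,1}$. Let $Z_j\subset\Cyl$ be the set of the $n_j$ points $x_j+2\pi il/n_j$, $0\le l<n_j$. These correspond to zeros of $f$.

\begin{lem}\label{ring}
For each $v\in Z_j$ there is a conformal map
$$
\psi_v:\DD(0,e^{y_j}/20)\to\DD(v,1/10)
$$
onto its image, with $\psi_v(0)=v$ and $f\circ h\circ\psi_v=\mathrm{id}$. It is Lipschitz with constant $2e^{-y_j}/n_j$, and its domain contains $Q_j$. If $w\in R_j$, then either $f(h(w))\in A_{j,1}$, or $w\in\psi_v(Q_j)$ for some $v\in Z_j$.
\end{lem}

\begin{proof}
For $\re w\in H_j$ we have
\begin{equation}\label{near-ring}
f(e^w)=(-1)^je^{y_j+d_j(w-x_j)}(1-u_j)\,e^{E_j(w)},
\end{equation}
where $E_j=\sum_{l<j}\log(1-u_l^{-1})+\sum_{l>j}\log(1-u_l)$. For $l\ne j$ we have $|\re w-x_l|\ge g_l\ge\sqrt L$. So $|E_j|\le4e^{-\sqrt L}$.

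Write $w=v+\zeta/n_j$ and $\theta=d_j/n_j\in(0,1]$. Then $f(e^w)=\kappa e^{y_j}p(\zeta)$, where $\kappa$ is a constant of modulus $1$ and
$$
p(\zeta)=e^{\theta\zeta}(e^\zeta-1)\,e^{E_j(v+\zeta/n_j)} .
$$
For $|\zeta|\le1/10$, the derivative of $e^{\theta\zeta}(e^\zeta-1)$ differs from $1$ by at most
$$
\sum_{m\ge1}\frac{(1+\theta)^{m+1}-\theta^{m+1}}{m!\,10^m}\le2e^{0.2}-e^{0.1}-1<0.35 .
$$
By Cauchy's estimate for $E_j$, and since $L$ is large, $|p'-1|\le1/2$ on this disc. Thus $|p(\zeta)-p(\zeta')|\ge|\zeta-\zeta'|/2$ there, and $p(\DD(0,1/10))\supset\DD(0,1/20)$. Define
$$
\psi_v(z)=v+n_j^{-1}p^{-1}(\kappa^{-1}e^{-y_j}z).
$$
We have $h=\exp$ on $\DD(v,1)$, and $|z|\le2e^{b_j}<e^{y_j}/20$ on $Q_j$. So $\psi_v$ has the stated properties.

Now let $w\in R_j$, $w'=B^{-1}(w)$ and $z=f(h(w))=f(e^{w'})$. Then $|\re w'-x_j|\le2g_j/3$. By \eqref{near-ring},
$$
\log|z|\le y_j+\tfrac23d_{j+1}g_j+1<y_j+d_{j+1}g_j-\tfrac12 .
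$$
So $z\in A_{j,1}\cup Q_j$. If $z\in Q_j$, then $|z|\le e^{b_j+1/2}$, and \eqref{near-ring} gives
$$
|1-e^{n_j(w'-x_j)}|\le e^{1-d_jg_j/3}\le e^{1-\sqrt L/3}.
$$
Hence $w'=v+\zeta/n_j$ with $v\in Z_j$ and $|\zeta|<1/10$. Since $p$ is injective on this disc, $w'=\psi_v(z)$. Finally $w=B(w')=w'$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{struc}.}
By (A) and \eqref{conj}, $f(A_{j,m})=A_{j,m+1}$, and $f^n\to\infty$ uniformly on $A_{j,m}$. Let $\Omega$ be the set of points whose orbit enters some $A_{j,m}$. It is an open subset of the Fatou set, and $f^{-1}(\Omega)=\Omega$. Put
$$
Y=h^{-1}(\CC\setminus\Omega),\qquad Y_k=Y\cap(\Delta_k\times\T).
$$
We first prove (ii) and (iii) with $Y_0$ and $\CC\setminus\Omega$ in place of $J_0$ and $J$. Then we show that $J=\CC\setminus\Omega$. The definition of $\Omega$, \eqref{conj} and Lemma \ref{ring} give the following facts.
\begin{itemize}
\item[(a)] $K\times\T\subset Y$, and $Y$ does not meet $\varphi^m(H_j)\times\T$ for $m\ge1$.
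\item[(b)] If $w\notin\bigcup_jR_j$, then $w\in Y$ if and only if $\Phi(w)\in Y$.
\item[(c)] $Y\cap(H_j\times\T)=\bigcup_{v\in Z_j}\psi_v(Q_j\setminus\Omega)$.
\end{itemize}

\smallskip

\noindent{\bf Claim 1:} For each $j\ge0$ there is a countable family $\mathscr T_j$ of maps $T$ from subsets of $Y_0$ into $Y$, with numbers $t_T>0$, such that
$$
Q_j\setminus\Omega=\{0\}\cup\bigcup_{T\in\mathscr T_j}h(T(Y_0)),\qquad\sum_{T\in\mathscr T_j}t_T\le72X_j^4e^{b_j}.
$$
Each $h\circ T$ is $t_T$-Lipschitz and has modulus at most $t_T$. The family consists of the translations by $kL$, $k\le0$, and finitely many other maps. The forward orbits of $h(w)$ and $h(T(w))$ under $f$ have a common point.

\smallskip

\noindent$\lhd$ The set $Q_j\setminus\Omega$ is the union of $\{0\}$ and the sets $h(Y_k')$, $k\le k_j+1$, where $Y_k'=Y_k\cap\{\re w\le b_j\}$.

If $k\le0$, then $Y_k'=Y_k=Y_0+kL$ by (b). We take $T(w)=w+kL$. By \eqref{lip-h} and $b_j\ge L/4$, we may put $t_T=4e^{b_j+kL}$.

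Let $1\le k\le k_j+1$. Every point of $Y_k'$ is $\Phi^k(w)$ for some $w\in\Delta\times\T$. By (a), none of $w,\Phi(w),\cdots,\Phi^{k-1}(w)$ lies in any $H_l\times\T$. So these points are regular, $f^k(h(w))=h(\Phi^k(w))$, and $w\in Y_0$ by (b). Moreover $\re\Phi^{k-1}(w)\le x_j-g_j$. By Lemma \ref{expansion} (i), the slope of $\Phi^k$ at $w$ is at most $X_j^2$. By (B), $\Delta$ splits into at most $k+1$ intervals $I$ such that $\Phi^k$ is affine on $I\times\T$. Hence $Y_k'$ is the union of the images of at most $k+1$ restrictions $T$ of $\Phi^k$ to subsets of $Y_0$, each of which is $X_j^2$-Lipschitz. By \eqref{lip-h} we may put $t_T=4X_j^2e^{b_j}$.

Since $x_j\ge c_j+k_jL\ge(k_j-1)L$, we have $k_j\le2X_j$. So
$$
\sum_Tt_T\le4X_j^2e^{b_j}\bigl(2+(k_j+2)^2\bigr)\le72X_j^4e^{b_j}.
$$
This proves the claim. \hfill$\rhd$

\smallskip

Since $b_j\to\infty$, every bounded set lies in some $Q_j$. So Claim 1 gives (iii).

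By (C), $\Phi^{k_j}:G_j\times\T\to H_j\times\T$ is an affine covering of degree $\Lambda_j$. The preimage $P_j$ of $Z_j$ consists of $n_j\Lambda_j$ equally spaced points of $\{c_j\}\times\T$. Put $P=\bigcup_jP_j$. Let $\mathscr S$ consist of all maps
$$
S=\Psi\circ\psi_v\circ h\circ T,\qquad j\ge0,\ v\in Z_j,\ T\in\mathscr T_j,
$$
where $\Psi$ is one of the $\Lambda_j$ inverse branches of this covering on $\DD(v,1/10)$. Put
$$
r_S=\frac{2e^{-y_j}}{n_j\Lambda_j}\,t_T .
$$
By Lemma \ref{ring} and Claim 1, $S$ is $r_S$-Lipschitz, and its image lies within $r_S$ of $\Psi(v)\in P$. By (A) and (b), $Y\cap(G_j\times\T)$ is the preimage of $Y\cap(H_j\times\T)$ under the covering. So (a), (c) and Claim 1 give
$$
Y_0=(C\times\T)\cup P\cup\bigcup_{S\in\mathscr S}S(Y_0).
$$
For each $j$ there are $n_j\Lambda_j$ pairs $(v,\Psi)$. By \eqref{cond} and \eqref{sum},
$$
\sum_{S\in\mathscr S}r_S\le144\sum_{j\ge0}X_j^4e^{-d_jg_j}\le144\sum_{j\ge0}(L+x_j)^4e^{-\sqrt{L+x_j}}\le\frac12 .
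$$
This gives (ii).

\smallskip

\noindent{\bf Claim 2:} $h(P)\cup h(K\times\T)\subset J$.

\smallskip

\noindent$\lhd$ We have $f^{k_j+1}(h(P_j))=\{0\}\subset J$, so $h(P)\subset J$. Since $C$ is a Cantor set, every neighborhood of a point of $C$ contains infinitely many $c_j$. Also $P_j$ consists of at least $2^j$ equally spaced points of $\{c_j\}\times\T$. So $C\times\T\subset\overline P$, and $h(C\times\T)\subset J$. The claim follows from \eqref{conj} and the complete invariance of $J$. \hfill$\rhd$

\smallskip

\noindent{\bf Claim 3:} Each $A_{j,m}$ is a Fatou component, and $J=\CC\setminus\Omega$.

\smallskip

\noindent$\lhd$ By Claim 2, $\partial A_{j,m}\subset J$, so $A_{j,m}$ is a Fatou component. Hence $\Omega$ is a union of Fatou components, and the set $\Omega'$ of Fatou points outside $\Omega$ is open.

For $S\in\mathscr S$, the forward orbits of $h(w)$ and $h(S(w))$ have a common point. So $h(w)\in J$ implies $h(S(w))\in J$. By Lemma \ref{null} and Claim 2, $h(Y_0\setminus W)\subset J$ for a set $W$ of zero one-dimensional measure. By Claim 1, $\Omega'$ is then contained in the countably many Lipschitz images $h(T(W))$. So $\Omega'$ is an open set of zero one-dimensional measure, and it is empty. \hfill$\rhd$

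\smallskip

Thus $Y_0=J_0$, and (ii) and (iii) hold as stated. To finish (i), it remains to exclude critical points in $J$. We have $f'(0)=e^L$. If $w\notin\bigcup_jR_j$, then $f$ is a local diffeomorphism at $h(w)$ by \eqref{conj}. If $w\in Y\cap R_j$, then $f$ is locally injective at $h(w)$ by (c) and Lemma \ref{ring}. \hfill$\Box$

\end{document}
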